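\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Ric}{\mathrm{Ric}}

\begin{document}

\title{\bf Distance-regular metric measure spaces are harmonic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A metric measure space is called distance-regular if the measure of the intersection of two balls is determined by their radii and the distance between their centers. We prove that a geodesic space with this property, even for small radii only, is a smooth harmonic Riemannian manifold. No curvature bound, dimension bound, compactness or group action is assumed. The result was previously known for compact RCD$(K,N)$ spaces. We also prove that a connected distance-regular space becomes geodesic when its metric is composed with a suitable increasing function. Hence the compact connected distance-regular spaces, and in particular the connected Delsarte spaces, are the spheres and the projective spaces. Finally, we exhibit a closed Riemannian manifold which is not locally homogeneous although the volume of a ball depends only on its radius. This answers a question going back to Kowalski and Vanhecke.
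\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Intersections of balls on Riemannian manifolds}

A Riemannian manifold is \textit{harmonic} if its small geodesic spheres have constant mean curvature. Szab\'o \cite{Sz90} showed that on a complete simply connected harmonic manifold, with distance $\dd$ and volume measure $\mm$, there is a function $V$ such that
\begin{equation}\label{DR}
\mm\big(B_r(x)\cap B_s(y)\big)=V\big(r,s,\dd(x,y)\big)\qquad\text{for all }x,y
\end{equation}
and all $r,s>0$. Csik\'os and Horv\'ath \cite{CH11} proved the converse among Riemannian manifolds. Szab\'o also proved that a compact simply connected harmonic manifold is a symmetric space of rank one. In the non-compact case there are in addition the examples of Damek and Ricci \cite{DR92}.

Formula \eqref{DR} does not refer to a differentiable structure. For a graph with its path metric and counting measure, it defines the distance-regular graphs \cite{BCN89}. It also holds on the locally compact connected two-point homogeneous spaces. These were classified by Wang \cite{Wa52} and Tits \cite{Ti55}, by means of the structure theory of their isometry groups.

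In the theory of codes and designs, Neumaier \cite{Ne81}, Godsil \cite{Go89} and Levenshtein \cite{Le98} replaced the group by axioms which imply \eqref{DR}. Many finite spaces satisfy these axioms without being homogeneous. The only connected examples in that literature are the spaces on Wang's list.

We are thus led to two questions.

\begin{ques}\label{q1}
Does \eqref{DR} force a connected metric measure space to be a Riemannian manifold? In particular, is there a compact connected example other than the spheres and the projective spaces?
\end{ques}

\begin{ques}[see \cite{KV82,CV97}]\label{q2}
Suppose that the volume of a ball in a Riemannian manifold depends only on its radius, which is the case $x=y$ of \eqref{DR}. Must the manifold be locally homogeneous?
\end{ques}

This paper answers both. To our knowledge both were open.

\subsection{Distance-regular metric measure spaces}

By a metric measure space $(X,\dd,\mm)$ we mean a complete separable metric space with more than one point, together with a Borel measure that has full support and is finite on bounded sets.

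\begin{defn}
Let $R\in(0,\infty]$. The space $(X,\dd,\mm)$ is \textit{distance-regular up to scale $R$} if there is a function $V$ such that \eqref{DR} holds for all $r,s\in(0,R)$. If $R=\infty$, it is called \textit{distance-regular}.
\end{defn}

The closest earlier work is due to Huang. Improving on Honda \cite{Ho21}, he proved in \cite{Hu23} that a compact non-collapsed RCD$(K,n)$ space is smooth if it is isometrically immersed by eigenfunctions. In \cite{Hu24} he went on to show that a compact RCD$(K,N)$ space satisfying \eqref{DR} is a smooth manifold. A synthetic lower Ricci bound is the starting point of these results, as it is of the recent regularity theory of Honda and Zhang \cite{HZ26}. Our first theorem needs neither such a bound nor compactness, and it uses only small balls.

\begin{thm}\label{main1}
Let $(X,\dd,\mm)$ be a geodesic metric measure space which is distance-regular up to some scale $R>0$. Then $(X,\dd)$ is isometric to a smooth complete harmonic Riemannian manifold $(M^n,g)$ without boundary, and $\mm$ is a constant multiple of $\vol_g$. The injectivity radius of $g$ is at least $\min\{R,\diam X\}$.
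\end{thm}

\begin{remark}
Conversely, a complete harmonic manifold with injectivity radius $\iota>0$ is distance-regular up to scale $\iota/2$. Indeed, an intersection of two such balls lifts to the universal cover, where Szab\'o's formula applies.
\end{remark}

If \eqref{DR} holds for all radii, the geodesic assumption can be reduced to connectedness. The metric is then determined only up to composition with an increasing function, because such a composition does not change the family of balls.

\begin{thm}\label{main2}
Let $(X,\dd,\mm)$ be a connected distance-regular metric measure space. There is a continuous strictly increasing function $f$ on $\dd(X\times X)$, with $f(0)=0$, such that $(X,f\circ\dd,\mm)$ is isomorphic to $(M^n,\dd_g,c\,\vol_g)$ for some $c>0$, where:
\begin{enumerate}
\item[$(1)$] if $X$ is bounded, $(M^n,g)$ is a round sphere $\mathbb S^n$ with $n\geqslant1$, or one of $\RR P^k$, $\mathbb CP^k$, $\mathbb HP^k$, $\mathbb OP^2$ with a multiple of its standard metric;
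\item[$(2)$] if $X$ is unbounded, $(M^n,g)$ is a complete, non-compact, simply connected harmonic manifold.
\end{enumerate}
\end{thm}

All the manifolds listed are distance-regular, so this answers Question \ref{q1}. Part (1) extends Wang's theorem to spaces on which no group is assumed to act. We do not classify the manifolds in (2). That is a separate problem of smooth Riemannian geometry; see \cite{He06,Ni05} for partial results.

\subsection{Delsarte spaces}

\begin{defn}[Delsarte space \cite{Ne81}]
A compact metric measure space $(X,\dd,\mm)$ is a \textit{Delsarte space} if, for all integers $i,j\geqslant0$, the integral
\[
\int_X\dd(x,z)^{2i}\,\dd(y,z)^{2j}\,\mathrm d\mm(z)
\]
is a polynomial in $\dd(x,y)^2$ of degree at most $\min\{i,j\}$.
\end{defn}

Under a condition on supports, Connett and Schwartz \cite{CS90} characterized the Jacobi polynomials by a product formula. That result concerns the spherical functions which such a space can have. The following one determines the space itself.

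\begin{cor}\label{cor}
A connected Delsarte space is one of the manifolds in Theorem \ref{main2}$(1)$, with a multiple of its volume measure and with the chordal metric
\[
\dd=a\sin\frac{\pi\,\dd_g}{2\,\diam(M,g)},\qquad a>0.
\]
\end{cor}

\subsection{One ball instead of two}

By Theorem \ref{main2}, a compact connected space satisfying \eqref{DR} is homogeneous. The corresponding condition on single balls does not imply this, even for smooth manifolds. Thus the answer to Question \ref{q2} is negative.

\begin{thm}\label{main3}
There is a real analytic Riemannian metric on $\mathbb S^7\times\mathbb T^3$ which is not locally homogeneous, and for which $\vol(B_r(p))$ is independent of $p$ for every $r>0$.
\end{thm}

\subsection{Outline of the proofs}

The proof of Theorem \ref{main1} rests on an idea of \cite{Hu23}. Suppose that a space has an isometric immersion $F$ whose components have controlled Laplacians. Take $n$ of the components as coordinates $u^1,\dots,u^n$. Then every component $w$ satisfies
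\begin{equation}\label{idea}
g^{ij}\,\partial_i\partial_jw+(\Delta u^j)\,\partial_jw=\Delta w,\qquad\text{while}\qquad g_{ij}=\langle\partial_iF,\partial_jF\rangle .
\end{equation}
No derivative of $g$ occurs in the first equation. So $F$ gains two derivatives over $g$, and the second equation returns one of them to $g$.

In \cite{Hu23} the immersion is given, and the Bochner inequality provides a $C^{1,1}$ structure from which to start. Here there is at first no immersion, no Laplacian and no Bochner inequality. We proceed in three steps.

\begin{enumerate}
\item We replace the heat kernel by an infinite convolution $K$ of Lipschitz bump functions, and put $F(x)=K(x,\cdot)\in L^2(\mm)$. By \eqref{DR}, $F$ maps geodesics of equal length to congruent curves. This makes $X$ a finite dimensional $C^1$ manifold and $F$ an isometric immersion. Such maps were used on smooth harmonic manifolds by Besse \cite{Be78} and Szab\'o \cite{Sz90}, and the curves are screw lines in the sense of \cite{NS41}. The passage from extendable geodesics to a submanifold is in the spirit of Lytchak \cite{Ly05}.
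\item Radial kernels commute. This lets us place a Laplacian between two factors of $K$, where it costs one Lipschitz bound from each. Hence all the functions $\Delta^jF$ are Lipschitz.
\item We show that \eqref{idea} can be started from a merely continuous metric. The estimates are uniform over the infinitely many components of $F$, which is enough to close the iteration.
\end{enumerate}

For Theorem \ref{main2} we show that composition of balls defines a continuous semigroup on an interval, and we linearize it. The argument parallels Zeuner's normalization of one-dimensional hypergroups \cite{Ze89}.

The manifold in Theorem \ref{main3} is of the type used by Gordon \cite{Go93} and Szab\'o \cite{Sz99} to construct isospectral pairs. We compare the heat kernels based at two of its points, and then recover the distance from the heat kernel.

\section{Notation and preliminary results}

We write $B_r(x)=\{\dd(x,\cdot)<r\}$ and $\bar B_r(x)=\{\dd(x,\cdot)\leqslant r\}$. A geodesic in a metric space is an isometric embedding of an interval. The norm and inner product of $L^2(\mm)$ are $|\cdot|$ and $\langle\cdot,\cdot\rangle$. The volume of the unit ball of $\RR^n$ is $\omega_n$. Repeated coordinate indices are summed.

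\subsection{First consequences of distance-regularity}

\begin{lem}\label{basic}
Let $(X,\dd,\mm)$ be distance-regular up to scale $R$.
\begin{enumerate}
\item[$(1)$] For $r<R$, the number $v(r):=\mm(B_r(x))$ does not depend on $x$. Closed bounded subsets of $X$ are compact.
\item[$(2)$] Let $\nu_{x,y}$ be the image of the restriction of $\mm$ to $B_R(x)\cap B_R(y)$ under the map $z\mapsto(\dd(x,z),\dd(y,z))$. Then $\nu_{x,y}$ depends only on $\dd(x,y)$.
\item[$(3)$] If $\dd(x',y')=\dd(x,y)$ and $z\in B_R(x)\cap B_R(y)$, then there is $z'$ with $\dd(x',z')=\dd(x,z)$ and $\dd(y',z')=\dd(y,z)$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $v(r)=V(r,r,0)>0$. Hence a bounded set contains only finitely many disjoint balls of radius $r$, and it is totally bounded. This proves (1).

A measure on $[0,R)^2$ that is finite on the rectangles $[0,r)\times[0,s)$, $r,s<R$, is determined by its values on them. This proves (2).

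Since $\mm$ has full support, $(\dd(x,z),\dd(y,z))$ lies in the support of $\nu_{x,y}=\nu_{x',y'}$. So it is a limit of pairs $(\dd(x',z_i),\dd(y',z_i))$. By (1), a subsequence of $(z_i)$ converges, which proves (3).
\end{proof}

\begin{lem}\label{prolong}
Suppose in addition that $X$ is geodesic, and let $0<r<\ell<\min\{R,\diam X\}$. Every geodesic of length $r$ can be prolonged, beyond either endpoint, to a geodesic of length $\ell$.
\end{lem}

\begin{proof}
Let the geodesic run from $x'$ to $y'$, and choose any geodesic $\gamma:[0,\ell]\to X$. Apply Lemma \ref{basic}(3) to $x=\gamma(0)$, $y=\gamma(r)$ and $z=\gamma(\ell)$. We obtain $z'$ with $\dd(y',z')=\ell-r$ and $\dd(x',z')=\ell$. Now append a geodesic from $y'$ to $z'$.
\end{proof}

\subsection{Results used in the proofs}

The following facts are contained in \cite[Corollary 9.18, Theorems 9.11, 9.19 and 6.2, Problem 6.1]{GT01}, combined with Morrey's embedding. We fix $\alpha=1/2$ and $p=2n$.

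\begin{thm}[Elliptic regularity]\label{ell}
Let $B'\Subset B\subset\RR^n$ be balls, $n\geqslant2$. Let $L=a^{ij}\partial_i\partial_j+b^j\partial_j$, where $(a^{ij})$ is continuous and positive definite on $\bar B$ and the $b^j$ are bounded. Let $h\in L^\infty(B)$.
\begin{enumerate}
\item[$(1)$] For any continuous boundary values, $Lw=h$ has a solution $w\in W^{2,p}_{\rm loc}(B)\cap C(\bar B)$.
\item[$(2)$] Such a solution satisfies $\|w\|_{C^{1,\alpha}(B')}\leqslant C(\|w\|_\infty+\|h\|_\infty)$.
\item[$(3)$] If $l\geqslant1$ and $a^{ij},b^j,h\in C^{l-1,\alpha}(\bar B)$, then
\[
\|w\|_{C^{l+1,\alpha}(B')}\leqslant C\big(\|w\|_\infty+\|h\|_{C^{l-1,\alpha}(\bar B)}\big).
\]
\end{enumerate}
The constants do not depend on $w$ or $h$.
\end{thm}

\begin{thm}[Ling \cite{Li65}; see also {\cite[Chapter 5]{KMP00}}]\label{ling}
Let $D\in(0,\infty]$. Let $\oplus$ be a continuous, commutative, associative and non-decreasing operation on $[0,D]$ with neutral element $0$. Suppose that $r\oplus r>r$ for $0<r<D$. Then there is a continuous strictly increasing $f:[0,D]\to[0,\infty]$ with $f(0)=0$ and
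\[
f(r\oplus s)=\min\{f(r)+f(s),\,f(D)\}.
\]
\end{thm}

\begin{thm}\label{szabo}
Let $(M^n,g)$ be a closed connected Riemannian manifold, $n\geqslant2$.
\begin{enumerate}
\item[$(1)$] {\rm(Szab\'o \cite{Sz90})} If $M$ is harmonic and simply connected, it is a symmetric space of rank one.
\item[$(2)$] {\rm(Bott--Samelson; see \cite[Chapters 5 and 7]{Be78})} If the injectivity radius of $M$ equals its diameter, then $M$ is simply connected or diffeomorphic to $\RR P^n$.
\end{enumerate}
\end{thm}

\section{The isometric immersion into $L^2$ via convolution}\label{sec3}

In this section and the next, $(X,\dd,\mm)$ satisfies the hypotheses of Theorem \ref{main1}. Decreasing $R$, we assume $R<\diam X$, and we fix a geodesic $\gamma_0:[0,R]\to X$.

\subsection{A substitute for the heat kernel}

A \textit{radial kernel of range $a<R$} is a bounded Borel function $P$ on $X\times X$ which depends only on $\dd(x,y)$ and vanishes when $\dd(x,y)>a$. Its profile $t\mapsto P(\gamma_0(0),\gamma_0(t))$ is a Borel function. We put
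\[
(P*Q)(x,y)=\int_XP(x,z)Q(z,y)\,\mathrm d\mm(z),\qquad (Pe)(x)=\int_XP(x,y)e(y)\,\mathrm d\mm(y).
\]

Let $P$ and $Q$ be radial kernels of ranges $a$ and $b$, with $a+b<R$. By Lemma \ref{basic}(2), $P*Q$ is a radial kernel of range $a+b$. In particular it is symmetric, and therefore
\begin{equation}\label{comm}
P*Q=Q*P.
\end{equation}
If $P$ is Lipschitz, so is $P*Q$. In every product below, the ranges add up to at most $R/2$.

A radial kernel acts boundedly on $L^2(\mm)$, by Schur's test and Lemma \ref{basic}(1). If $P$ is also Lipschitz, the Cauchy--Schwarz inequality gives
\begin{equation}\label{lipbound}
\|Pe\|_\infty+\Lip(Pe)\leqslant C(P)\,|e|,\qquad e\in L^2(\mm).
\end{equation}

For $i\geqslant1$ let $r_i=2^{-i-2}R$ and
\[
p_i(x,y)=c_i\max\{r_i-\dd(x,y),0\},
\]
where $c_i$ is chosen so that $\int p_i(x,y)\,\mathrm d\mm(y)=1$. By Lemma \ref{basic}(1), $c_i$ does not depend on $x$.

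For $N\geqslant j$, the kernel $p_j*\dots*p_N$ is $c_j$-Lipschitz in each variable. So it differs from $p_j*\dots*p_{N+1}$ by at most $c_jr_{N+1}$, and the limit
\[
K_j:=\lim_{N\to\infty}p_j*\dots*p_N
\]
exists uniformly. It is a Lipschitz radial kernel of range $\sum_{i\geqslant j}r_i\leqslant R/4$. It has integral $1$ in each variable, and $K_j=p_j*K_{j+1}$.

Put $K=K_1$ and
\[
F:X\longrightarrow L^2(\mm),\qquad F(x)=K(x,\cdot).
\]
The map $F$ is Lipschitz. Since $\langle F(x),F(y)\rangle=(K*K)(x,y)$, the number $|F(x)-F(y)|$ depends only on $\dd(x,y)$. The functions $F(\gamma_0(0))$ and $F(\gamma_0(R))$ are non-zero and have disjoint supports, so $F\circ\gamma_0$ is not constant.

\subsection{Images of geodesics}

Set $\rho=R/3$.

\begin{lem}\label{screw}
After dividing $F$ by a positive constant, the following holds for some non-decreasing function $\eta$ on $(0,\rho]$ with $\eta(0+)=0$. For every non-constant geodesic $\gamma$, the curve $c=F\circ\gamma$ is of class $C^1$, has unit speed, and satisfies
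\begin{equation}\label{taylor}
|c(t+h)-c(t)-hc'(t)|\leqslant|h|\,\eta(|h|),\qquad0<|h|\leqslant\rho,
\end{equation}
whenever $t$ and $t+h$ lie in its domain.
\end{lem}

\begin{proof}
The curve $c_0=F\circ\gamma_0$ is a Lipschitz curve in a Hilbert space. So it is differentiable at some $t_0\in[\rho,2\rho]$. Write
\[
q_h=\frac{c(t+h)-c(t)}{h},\qquad q^0_h=\frac{c_0(t_0+h)-c_0(t_0)}{h}.
\]
For $0<|h|,|h'|\leqslant\rho$, the triangle with vertices $c(t),c(t+h),c(t+h')$ has the same side lengths as the triangle with vertices $c_0(t_0),c_0(t_0+h),c_0(t_0+h')$. Hence
\[
|q_h|=|q_h^0|,\qquad|q_h-q_{h'}|=|q^0_h-q^0_{h'}|.
\]
It follows that $c'(t)$ exists for every $t$, that $|c'(t)|=\sigma:=|c_0'(t_0)|$, and that $|q_h-c'(t)|=|q_h^0-c_0'(t_0)|$.

This applies in particular to $c_0$, which is not constant. So $\sigma>0$. Divide $F$ by $\sigma$, and then define
\[
\eta(r)=\sup_{0<|h|\leqslant r}|q_h^0-c_0'(t_0)|.
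\]
This gives \eqref{taylor}. Applying \eqref{taylor} at both $t$ and $t+h$ gives $|c'(t+h)-c'(t)|\leqslant2\eta(|h|)$.
\end{proof}

From now on $F$ is the normalized map, so that $F(x)=\sigma^{-1}K(x,\cdot)$. For $x\in X$ define
\[
S_x=\{(F\circ\gamma)'(0):\gamma:[0,\rho]\to X\text{ is a geodesic with }\gamma(0)=x\},
\]
and let $T_x=\{\lambda\xi:\lambda\geqslant0,\ \xi\in S_x\}$. By Lemma \ref{prolong}, $S_x$ is non-empty and contains the initial velocity of every shorter geodesic issuing from $x$. Thus, whenever $0<r=\dd(x,y)\leqslant\rho$,
\begin{equation}\label{first}
|F(y)-F(x)-r\xi|\leqslant r\,\eta(r)\qquad\text{for some }\xi\in S_x.
\end{equation}

\begin{lem}\label{tangent}
Each $T_x$ is a linear subspace of $L^2(\mm)$, whose dimension $n\geqslant1$ is finite and independent of $x$. The orthogonal projection $\Pi_x$ onto $T_x$ satisfies
\begin{equation}\label{tilt}
|\xi-\Pi_x\xi|\leqslant4\eta\big(2\dd(x,y)\big)\qquad\text{for }\xi\in S_y,\ 0<\dd(x,y)\leqslant\rho/2,
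\end{equation}
and it depends continuously on $x$ in the operator norm.
\end{lem}

\begin{proof}
By the Arzel\`a--Ascoli theorem, any sequence of geodesics $[0,\rho]\to X$ issuing from $x$ has a uniformly convergent subsequence. By \eqref{taylor}, the initial velocities of its images converge too. So $S_x$ is compact and $T_x$ is closed. Prolonging geodesics backwards shows that $S_x=-S_x$.

Let $\xi_1,\xi_2\in T_x$. Following the corresponding geodesics, we find points $y_{i,t}$ with $\dd(x,y_{i,t})=t|\xi_i|$ and
\[
F(y_{i,t})=F(x)+t\xi_i+o(t)\qquad\text{as }t\downarrow0.
\]
Let $z_t$ be the midpoint of a geodesic from $y_{1,t}$ to $y_{2,t}$. Applying \eqref{taylor} at $z_t$ in both directions gives
\[
F(z_t)=\tfrac12\big(F(y_{1,t})+F(y_{2,t})\big)+o(t)=F(x)+\tfrac t2(\xi_1+\xi_2)+o(t).
\]
Since $\dd(x,z_t)=O(t)$, \eqref{first} shows that $F(z_t)-F(x)$ lies within $o(t)$ of the closed cone $T_x$. Hence $\xi_1+\xi_2\in T_x$. So $T_x$ is a linear subspace. Its unit sphere $S_x$ is compact, so its dimension is finite.

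Now let $\delta=\dd(x,y)$, and let $\gamma$ be a geodesic from $y$ with $(F\circ\gamma)'(0)=\xi$. By \eqref{first}, the vectors $F(\gamma(\delta))-F(x)$ and $F(y)-F(x)$ lie within $2\delta\eta(2\delta)$ and $\delta\eta(\delta)$ of $T_x$, respectively. Their difference lies within $\delta\eta(\delta)$ of $\delta\xi$. This proves \eqref{tilt}.

The estimate also holds with $x$ and $y$ exchanged. Therefore
\[
\|\Pi_x-\Pi_y\|=\|\Pi_x(I-\Pi_y)-(I-\Pi_x)\Pi_y\|\leqslant8\eta(2\delta).
\]
So $\dim T_x$ is locally constant, and it is constant because $X$ is connected.
\end{proof}

\subsection{The $C^1$ structure}

Choose $r_0\leqslant\rho/2$ with $\eta(2r_0)\leqslant1/10$. Given $x_0\in X$, choose an orthonormal basis $e_1,\dots,e_n$ of $T_{x_0}$ and use it to identify $T_{x_0}$ with $\RR^n$. Define
\begin{equation}\label{chart}
u=(u^1,\dots,u^n):B_{r_0}(x_0)\longrightarrow\RR^n,\qquad u^j(y)=\langle F(y)-F(x_0),e_j\rangle.
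\end{equation}

\begin{prop}\label{C1}
The maps \eqref{chart} are bi-Lipschitz onto open subsets of $\RR^n$, and they form a $C^1$ atlas in which $F$ is a $C^1$ immersion. The continuous Riemannian metric $g=F^*g_{L^2(\mm)}$ induces the distance $\dd$.
\end{prop}

\begin{proof}
Let $y\in B_{r_0}(x_0)$. By \eqref{tilt}, $|\Pi_{x_0}\xi|\geqslant3/5$ for $\xi\in S_y$. So $\Pi_{x_0}:T_y\to T_{x_0}$ is an isomorphism, and \eqref{first} gives
\[
\tfrac12\dd(y,y')\leqslant|u(y')-u(y)|\leqslant\dd(y,y'),\qquad y,y'\in B_{r_0}(x_0).
\]

To see that the image is open, let $\bar B_s(y)\subset B_{r_0}(x_0)$, and let $a\in\RR^n$ satisfy $|a-u(y)|<s/4$. At points at distance $s$ from $y$ we have $|u-a|>s/4$. So the minimum of $|u-a|^2$ on $\bar B_s(y)$ is attained at some $y'\in B_s(y)$. Differentiating along all geodesics from $y'$, and using $S_{y'}=-S_{y'}$, we find that $u(y')-a$ is orthogonal to $\Pi_{x_0}T_{y'}=T_{x_0}$. Hence $u(y')=a$.

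Let $G=F\circ u^{-1}$. By \eqref{first},
\[
F(y')-F(y)=(\Pi_{x_0}|_{T_y})^{-1}\big(u(y')-u(y)\big)+o\big(\dd(y,y')\big).
\]
So $G$ is differentiable at $u(y)$, with injective derivative
\[
(\Pi_{x_0}|_{T_y})^{-1}=\Pi_y\,(\Pi_{x_0}\Pi_y|_{T_{x_0}})^{-1}.
\]
This is continuous in $y$ by Lemma \ref{tangent}. The components of any other chart are affine functions of $F$, so the transition maps are $C^1$.

By \eqref{first}, $|F(y)-F(y')|/\dd(y,y')\to1$ uniformly as $\dd(y,y')\to0$. So the $g$-length of a piecewise $C^1$ curve equals its $\dd$-length. By Lemma \ref{screw}, the geodesics of $X$ are $C^1$ curves. Hence $\dd_g=\dd$.
\end{proof}

\section{Smoothness}\label{sec4}

\subsection{The measure and the Laplacian of the immersion}

Since $g$ is continuous, the image of $B_r(y)$ in a chart lies between the $g(y)$-ellipsoids of radii $(1\pm o(1))r$ as $r\to0$, locally uniformly in $y$. The next lemma is Christensen's argument for uniformly distributed measures \cite{Ch70}.

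\begin{lem}\label{measure}
There is $c>0$ such that $\mm=c\,\vol_g$.
\end{lem}

\begin{proof}
For $\psi\in C_c(X)$, Fubini's theorem gives
\[
\frac{v(r)}{\omega_nr^n}\int\psi\,\mathrm d\vol_g=\int\left(\frac1{\omega_nr^n}\int_{B_r(y)}\psi\,\mathrm d\vol_g\right)\mathrm d\mm(y)\ \longrightarrow\ \int\psi\,\mathrm d\mm
\]
as $r\to0$. Taking one non-zero $\psi\geqslant0$ shows that $v(r)/(\omega_nr^n)$ has a limit $c\in(0,\infty)$. Taking an arbitrary $\psi$ then proves the lemma.
\end{proof}

For a Lipschitz function $w$ and a bounded function $h$, we write $\Delta w=h$ if
\[
\int g(\nabla w,\nabla\psi)\,\mathrm d\mm=-\int h\psi\,\mathrm d\mm
\]
for every compactly supported Lipschitz function $\psi$. For $r<R/4$ put
\begin{align*}
\Delta_rw(x)&=\frac{2(n+2)}{r^2v(r)}\int_{B_r(x)}\big(w(y)-w(x)\big)\,\mathrm d\mm(y),\\
\mathcal E_r(w,\psi)&=\frac{n+2}{r^2v(r)}\int_X\int_{B_r(x)}\big(w(y)-w(x)\big)\big(\psi(y)-\psi(x)\big)\,\mathrm d\mm(y)\,\mathrm d\mm(x).
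\end{align*}
For $w$ and $\psi$ as above, we have
\begin{equation}\label{energy}
-\int\psi\,\Delta_rw\,\mathrm d\mm=\mathcal E_r(w,\psi)\ \longrightarrow\ \int g(\nabla w,\nabla\psi)\,\mathrm d\mm\qquad\text{as }r\to0.
\end{equation}
The equality follows by symmetrizing in $x$ and $y$. The limit follows from Rademacher's theorem, Lemma \ref{measure} and dominated convergence, because the mean of $z^iz^j$ over the ball of radius $r$ in $\RR^n$ is $r^2\delta^{ij}/(n+2)$.

\begin{lem}\label{bracket}
Let $P$ and $Q$ be Lipschitz radial kernels of ranges $a$ and $b$, with $a+b\leqslant R/4$. Then
\[
[P,Q](x,y):=-\int_Xg\big(\nabla P(x,\cdot),\nabla Q(y,\cdot)\big)\,\mathrm d\mm
\]
is a radial kernel of range $a+b$, and $\Delta\big((P*Q)e\big)=[P,Q]e$ for all $e\in L^2(\mm)$.
\end{lem}

\begin{proof}
The operator $\Delta_r$ is a linear combination of the identity and the radial kernel $\mathbf 1_{\{\dd<r\}}$. Let it act on the first variable of a kernel. Then $\Delta_r(P*Q)$ is radial, and \eqref{comm} gives
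\[
\Delta_r(P*Q)(x,y)=(P*\Delta_rQ)(x,y)=-\mathcal E_r\big(Q(y,\cdot),P(x,\cdot)\big).
\]
The right side is bounded in absolute value by $(n+2)\Lip(P)\Lip(Q)\,v(R/2)$. By \eqref{energy} it converges to $[P,Q](x,y)$. So $[P,Q]$ is a bounded Borel function which depends only on the distance. It vanishes when $\dd(x,y)>a+b$, by its definition.

By dominated convergence, $\Delta_r((P*Q)e)\to[P,Q]e$ pointwise, and these functions are uniformly bounded. A second application of \eqref{energy} finishes the proof.
\end{proof}

For $e\in L^2(\mm)$, let $w_e=\langle F,e\rangle=\sigma^{-1}Ke$ be the corresponding component of $F$.

\begin{prop}\label{iterated}
For each $j\geqslant0$ there is a Lipschitz radial kernel $K^{(j)}$ of range $R/4$ such that $\Delta^jw_e=\sigma^{-1}K^{(j)}e$ for all $e\in L^2(\mm)$. In particular,
\begin{equation}\label{uniform}
\|\Delta^jw_e\|_\infty+\Lip(\Delta^jw_e)\leqslant C_j|e|.
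\end{equation}
\end{prop}

\begin{proof}
Let $K^{(0)}=K$, and for $j\geqslant1$ let
\[
K^{(j)}=[p_1,p_2]*\dots*[p_{2j-1},p_{2j}]*K_{2j+1}.
\]
This kernel is Lipschitz because its last factor is. Let $L_j$ be obtained from $K^{(j)}$ by replacing $K_{2j+1}$ with $K_{2j+3}$. By \eqref{comm},
\[
K^{(j)}=p_{2j+1}*p_{2j+2}*L_j,\qquad K^{(j+1)}=[p_{2j+1},p_{2j+2}]*L_j.
\]
Lemma \ref{bracket}, applied to $L_je\in L^2(\mm)$, gives $\Delta(K^{(j)}e)=K^{(j+1)}e$. The bound \eqref{uniform} follows from \eqref{lipbound}.
\end{proof}

\subsection{The bootstrap}

If $n=1$, then $X$ is isometric to a line or a circle, and its metric is smooth and harmonic. So let $n\geqslant2$.

Fix a chart \eqref{chart} with image $\Omega$, and regard functions on its domain as functions on $\Omega$. Up to an additive constant, $u^j$ equals $w_{e_j}$. Hence $b^j:=\Delta u^j$ is bounded and Lipschitz. Put
\[
L=g^{ij}\partial_i\partial_j+b^j\partial_j.
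\]

\begin{lem}\label{nondiv}
If $w$ is Lipschitz and $\Delta w=h$ is bounded, then $w\in W^{2,p}_{\rm loc}(\Omega)$ and $Lw=h$ almost everywhere.
\end{lem}

\begin{proof}
Let $\phi\in C^\infty(\Omega)$, and let $\psi$ be Lipschitz with compact support in $\Omega$. Test the equation $\Delta u^j=b^j$ with $\psi\,\partial_j\phi$ and sum over $j$. We obtain
\begin{equation}\label{weak}
\int g^{ij}\,\partial_i\psi\,\partial_j\phi\,\mathrm d\vol_g=-\int\psi\,L\phi\,\mathrm d\vol_g.
\end{equation}
No derivative of $g$ has been taken. By approximation, \eqref{weak} holds for $\phi\in W^{2,p}_{\rm loc}$ and compactly supported $\psi\in W^{1,2}$.

Let $B\Subset\Omega$ be a ball. By Theorem \ref{ell}(1), there is $\phi\in W^{2,p}_{\rm loc}(B)\cap C(\bar B)$ with $L\phi=h$ in $B$ and $\phi=w$ on $\partial B$. By \eqref{weak}, $\phi-w$ is weakly $g$-harmonic in $B$. For $\varepsilon>0$, the functions $\max\{\pm(\phi-w)-\varepsilon,0\}$ have compact support in $B$. Testing with them shows that they vanish. Hence $w=\phi$ on $B$.
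\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
\textbf{Step 1.} We prove by induction on $l\geqslant1$ that
\begin{equation}\label{ind}
\sup_{|e|\leqslant1}\|\Delta^jw_e\|_{C^{l,\alpha}(B)}<\infty\qquad\text{for all }j\geqslant0\text{ and all balls }B\Subset\Omega.
\end{equation}
Lemma \ref{nondiv} gives
\begin{equation}\label{pde}
L(\Delta^jw_e)=\Delta^{j+1}w_e.
\end{equation}
So the case $l=1$ follows from \eqref{uniform} and Theorem \ref{ell}(2).

Assume \eqref{ind} for some $l$. Let $|\beta|\leqslant l$ and $y\in\Omega$. The map $e\mapsto\partial^\beta w_e(y)$ is a bounded linear functional, so it is represented by some $G_\beta(y)\in L^2(\mm)$. Take the supremum over $|e|\leqslant1$ in the H\"older estimates and in Taylor's formula for $w_e$. This shows that $G=F\circ u^{-1}$ belongs to $C^{l,\alpha}(B;L^2(\mm))$, with $\partial^\beta G=G_\beta$. Consequently
\[
g_{ij}=\langle\partial_iG,\partial_jG\rangle\in C^{l-1,\alpha}_{\rm loc}(\Omega).
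\]
By the induction hypothesis, $b^j\in C^{l,\alpha}_{\rm loc}(\Omega)$, and the right side of \eqref{pde} is locally bounded in $C^{l,\alpha}$, uniformly for $|e|\leqslant1$. Theorem \ref{ell}(3) now gives \eqref{ind} for $l+1$.

It follows that $F$ is smooth in every chart \eqref{chart}. Hence so are $g$ and the transition maps. Together with Proposition \ref{C1} and Lemma \ref{measure}, this shows that $X$ is a smooth complete Riemannian manifold without boundary and that $\mm=c\,\vol_g$.

\textbf{Step 2.} We show that $g$ is harmonic. Write $\langle F(x),F(y)\rangle=\varphi(\dd(x,y))$. The function $\varphi(t)=\langle F(\gamma_0(0)),F(\gamma_0(t))\rangle$ is smooth on $[0,R]$, and
\[
2\varphi(0)-2\varphi(t)=|F(\gamma_0(t))-F(\gamma_0(0))|^2=t^2+o(t^2).
\]
So $\varphi'(t)\neq0$ for small $t>0$.

Fix $x$ and let $r=\dd(x,\cdot)$. Apply Proposition \ref{iterated} with $e=F(x)$. On a small punctured ball about $x$ we get
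\[
\varphi''(r)+\varphi'(r)\,\Delta r=\sigma^{-2}(K^{(1)}*K)(\cdot,x).
\]
The right side depends only on $r$. Hence so does $\Delta r$, which is the mean curvature of the geodesic spheres about $x$.

\textbf{Step 3.} Return to the original value of $R$. A Riemannian geodesic is determined by any of its initial segments. So Lemma \ref{prolong} shows that every geodesic is minimizing up to any length less than $\min\{R,\diam X\}$. This is the bound on the injectivity radius.
\end{proof}

\section{Connected distance-regular spaces}

In this section $(X,\dd,\mm)$ is connected and distance-regular. Let $D=\diam X$ and $I=\dd(X\times X)$. By Lemma \ref{basic}(1) and connectedness, $I=[0,D]$ if $D<\infty$, and $I=[0,\infty)$ otherwise. Lemma \ref{basic}(3), applied with $x=y$, shows that $\dd(x,X)=I$ for every $x$.

\subsection{Recovering a geodesic metric}

\begin{lem}\label{balls}
The function $\dd(x,\cdot)$ has no local minimum other than $x$. Every closed ball is connected.
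\end{lem}

\begin{proof}
Suppose that $y$ is a local minimum and that $t=\dd(x,y)>0$. Then for some $\varepsilon>0$ there is no $z$ with $\dd(y,z)<\varepsilon$ and $\dd(x,z)<t$. By Lemma \ref{basic}(3), the same holds with $y$ replaced by any point at distance $t$ from $x$. So the closed set $\{\dd(x,\cdot)\geqslant t\}$ is open. It contains $y$ but not $x$, which contradicts connectedness.

Suppose that $\bar B_r(x)$ is the disjoint union of two non-empty compact sets $A$ and $A'$, with $x\in A$. A point of $A'$ closest to $x$ would then be a local minimum of $\dd(x,\cdot)$.
\end{proof}

For $r\in I$, consider the relation $E_r=\{(x,y):\dd(x,y)\leqslant r\}$.

\begin{lem}\label{semigroup}
There is an operation $\oplus$ on $I$ such that $E_r\circ E_s=E_{r\oplus s}$. It is continuous, commutative, associative and non-decreasing, and $0$ is its neutral element. Moreover
\[
\max\{r,s\}\leqslant r\oplus s\leqslant r+s,\qquad\text{and}\qquad r\oplus r>r\ \text{ for }0<r<D.
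\]
\end{lem}

\begin{proof}
By Lemma \ref{basic}(3), whether $(x,y)$ belongs to $E_r\circ E_s$ depends only on $\dd(x,y)$. For fixed $x$, the set of such $y$ is $\bigcup_{z\in\bar B_r(x)}\bar B_s(z)$. This set is compact, contains $x$, and is connected by Lemma \ref{balls}. So the distances from $x$ to its points fill an interval $[0,t]$. We put $r\oplus s=t$.

The map $r\mapsto E_r$ is strictly increasing on $I$, and the relations $E_r$ are symmetric. This gives the algebraic properties of $\oplus$, and the triangle inequality gives $r\oplus s\leqslant r+s$. If $r>0$ and $r\oplus r=r$, then $E_r$ is an equivalence relation with open classes. So it has only one class, and $r=D$.

It remains to prove continuity. If $r_i\downarrow r$ and $s_i\downarrow s$, then $\bigcap_iE_{r_i}\circ E_{s_i}=E_r\circ E_s$, because closed balls are compact. Hence $r_i\oplus s_i\downarrow r\oplus s$.

Next let $0<\varepsilon\in I$. If $r>0$, Lemma \ref{balls} provides $r'<r$ with $r\leqslant r'\oplus\varepsilon$. If $r=0$, take $r'=0$. Choose $s'$ in the same way. Then
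\[
r\oplus s\leqslant(r'\oplus s')\oplus\varepsilon\oplus\varepsilon\leqslant(r'\oplus s')+2\varepsilon.
\]
Since $\oplus$ is non-decreasing, these two facts imply that it is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
If $D=\infty$, extend $\oplus$ to $[0,\infty]$ by $r\oplus\infty=\infty$. The extension is continuous because $r\oplus s\geqslant\max\{r,s\}$. In either case, let $f$ be given by Theorem \ref{ling}.

If $D<\infty$, join two points at distance $D$ by a finite chain with steps at most $D/2$. This shows that $f(D)<\infty$. If $D=\infty$, then $f(D)=\infty$, since otherwise $r\oplus r=\infty$ for some finite $r$.

Put $\delta=f\circ\dd$. Since $\dd(x,y)\leqslant\dd(x,z)\oplus\dd(z,y)$, the function $\delta$ is a metric. It has the same balls and the same bounded sets as $\dd$. So its closed balls are compact, and $(X,\delta,\mm)$ is distance-regular.

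Given $x$ and $y$, choose $r$ with $2f(r)=\delta(x,y)$. Then $r\oplus r=\dd(x,y)$, so $(x,y)\in E_r\circ E_r$. In other words, $x$ and $y$ have a $\delta$-midpoint. Thus $(X,\delta)$ is geodesic.

By Theorem \ref{main1} with $R=\infty$, the space $(X,\delta)$ is a harmonic manifold $(M^n,g)$ whose injectivity radius equals its diameter, and $\mm=c\,\vol_g$.

If $D=\infty$, the exponential maps are diffeomorphisms, and we obtain (2). Let $D<\infty$. For $n=1$, $M$ is a circle. For $n\geqslant2$ we apply Theorem \ref{szabo}. Either $M$ is a simply connected compact symmetric space of rank one, or it is diffeomorphic to $\RR P^n$. In the second case its universal cover is a rank one symmetric space diffeomorphic to $\mathbb S^n$, hence a round sphere. The deck involution has no fixed points, so it is the antipodal map. This proves (1).
\end{proof}

\subsection{The classification of connected Delsarte spaces}

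\begin{proof}[Proof of Corollary \ref{cor}]
The measure $\nu_{x,y}$ of Lemma \ref{basic}(2), defined with $R=\infty$, lives on a compact square in $[0,\infty)^2$. By the Stone--Weierstrass theorem, it is determined by its even moments. By hypothesis these depend only on $\dd(x,y)$. So $X$ is distance-regular, and Theorem \ref{main2}(1) applies.

Let $D_g=\diam(M,g)$ and $\zeta=\cos(\pi\dd_g/D_g)$. Let $Z_k$ be the kernel of the projection onto the $k$-th eigenspace of the Laplacian of $M$. It is classical that $Z_k$ is a multiple of a Jacobi polynomial of degree $k$ in $\zeta$, and that the $Z_k$ form an orthogonal basis of the square integrable radial kernels; see for instance \cite{Le98}. Write $C=\dd^2=\sum_kc_kZ_k$.

The Delsarte condition with $i=1$ says that $C*C^j\in\mathrm{span}\{1,C\}$ for all $j$, where $C^j$ is the pointwise power. Since $C$ is a strictly increasing continuous function of $\dd_g$, each $Z_k$ is a uniform limit of polynomials in $C$. Therefore
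\[
c_kZ_k=C*Z_k\in\mathrm{span}\{1,C\},
\]
after normalizing $\mm=\vol_g$.

As $C$ is not constant, $c_k\neq0$ for some $k\geqslant1$. Then $Z_k$ is a non-constant affine function of $C$, so it is strictly monotone in $\zeta$. It has $k$ zeros in $(-1,1)$, so $k=1$. Since $C$ vanishes on the diagonal, it is a multiple of $1-\zeta=2\sin^2(\pi\dd_g/2D_g)$.
\end{proof}

\section{Examples}

We first note that the hypotheses of Theorems \ref{main1} and \ref{main2} are needed.

\begin{exmp}
Connectedness cannot be dropped. The $p$-adic integers with Haar measure form a compact two-point homogeneous space, which is therefore distance-regular.

Nor does one ball suffice for Theorem \ref{main1}. Consider a non-Euclidean finite dimensional normed space, or the Heisenberg group with its Carnot--Carath\'eodory metric. These are geodesic spaces that are not Riemannian, and the Haar measure of a ball depends only on its radius.
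\end{exmp}

We turn to the example for Theorem \ref{main3}. Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the imaginary units of the quaternions, with $\epsilon_1\epsilon_2=\epsilon_3$. On $\RR^8=\mathbb H\oplus\mathbb H$ define
\[
J_i(q_1,q_2)=(\epsilon_iq_1,-\epsilon_iq_2),\qquad i=1,2,3.
\]
These maps are skew-symmetric and satisfy $J_iJ_j+J_jJ_i=-2\delta_{ij}$. Two consequences will be used:
\begin{enumerate}
\item for each $x\in\mathbb S^7$, the vectors $x,J_1x,J_2x,J_3x$ are orthonormal;
\item for $\mu\in\RR^3$, the map $J_\mu=\sum_i\mu_iJ_i$ satisfies $J_\mu^2=-|\mu|^2$.
\end{enumerate}

Let $X_i(x)=J_ix$, which is a Killing field of the round sphere, and let $\lambda_i$ be its dual $1$-form. On $M=\mathbb S^7\times(\RR/2\pi\mathbb Z)^3$, with coordinates $\tau_i$ on the torus and $\partial_i=\partial/\partial\tau_i$, put
\[
g=g_{\mathbb S^7}+\sum_{i=1}^3(d\tau_i-\lambda_i)^2.
\]
The volume measure of $g$ is the product measure, and the translations of the torus are isometries.

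\begin{proof}[Proof of Theorem \ref{main3}]
\textbf{Step 1.} We show that the volume of a ball does not depend on its center. For a function $w$ on $M$,
\[
|\nabla w|_g^2=\Big|\nabla^{\mathbb S^7}w+\sum_i(\partial_iw)X_i\Big|^2+\sum_i(\partial_iw)^2.
\]
The $X_i$ are orthonormal and divergence free, so
\[
\Delta_g=\Delta_{\mathbb S^7}+2\sum_iX_i\partial_i+2\sum_i\partial_i^2.
\]
On functions of the form $w(x)e^{\sqrt{-1}\,\mu\cdot\tau}$, with $\mu\in\mathbb Z^3$, this acts as
\[
L_\mu=\Delta_{\mathbb S^7}+2\sqrt{-1}\sum_i\mu_iX_i-2|\mu|^2.
\]

The operator $L_\mu$ commutes with every orthogonal map that commutes with $J_\mu$. These maps form $O(8)$ if $\mu=0$, and otherwise the unitary group of the complex structure $J_\mu/|\mu|$. Two pairs of unit vectors with the same Hermitian product differ by a unitary map. So the heat kernel $k_\mu(x,y,t)$ of $L_\mu$ depends on $(x,y)$ only through $\langle x,y\rangle$ and $\langle J_\mu x,y\rangle$. The heat kernel of $M$ is
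\[
H\big((x,\tau),(y,\tau'),t\big)=(2\pi)^{-3}\sum_{\mu\in\mathbb Z^3}k_\mu(x,y,t)\,e^{\sqrt{-1}\,\mu\cdot(\tau-\tau')}.
\]

Given $x,x'\in\mathbb S^7$, choose $A\in O(8)$ with $Ax=x'$ and $AJ_ix=J_ix'$ for $i=1,2,3$. Then, for all $y$ and $\mu$,
\[
\langle x',Ay\rangle=\langle x,y\rangle,\qquad\langle J_\mu x',Ay\rangle=\langle J_\mu x,y\rangle.
\]
So the volume preserving diffeomorphism $\Psi(y,\tau)=(Ay,\tau)$ satisfies
\[
H\big((x',0),\Psi(q),t\big)=H\big((x,0),q,t\big)\qquad\text{for all }q\in M,\ t>0.
\]
Varadhan's formula $\dd_g^2=-\lim_{t\downarrow0}4t\log H$ \cite{Va67} now gives $\dd_g((x',0),\Psi(q))=\dd_g((x,0),q)$. Thus $\Psi$ maps $B_r((x,0))$ onto $B_r((x',0))$ for every $r$. The translations of the torus take care of the remaining centers.

\textbf{Step 2.} We show that $g$ is not locally homogeneous. For $\xi\in T\mathbb S^7$, let $\tilde\xi=\xi+\sum_i\lambda_i(\xi)\partial_i$ be its horizontal lift. On the sphere we have
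\[
d\lambda_i(\xi,\xi')=2\langle J_i\xi,\xi'\rangle,\qquad\delta d\lambda_i=12\lambda_i.
\]
The formulas for a Riemannian submersion with totally geodesic flat fibers \cite[Chapter 9]{Be87} give
\begin{align*}
\Ric(\tilde\xi,\tilde\xi)&=6|\xi|^2-2\sum_i\big(|\xi|^2-\lambda_i(\xi)^2\big)=2\sum_i\lambda_i(\xi)^2,\\
\Ric(\partial_i,\partial_j)&=6\delta_{ij},\qquad\Ric(\tilde\xi,\partial_i)=\pm6\lambda_i(\xi).
\end{align*}
The sign plays no role. On each plane spanned by $\tilde X_i$ and $\partial_i$, the Ricci tensor has determinant $12-36\neq0$. It annihilates the orthogonal complement of these three planes. So the image of the Ricci endomorphism is the distribution
\[
\mathcal V=\mathrm{span}\{X_1,X_2,X_3,\partial_1,\partial_2,\partial_3\}.
\]
Every local isometry therefore preserves $\mathcal V$, and with it the tensor $\Lambda^2\mathcal V\to TM/\mathcal V$ given by the Lie bracket.

The fields $\partial_i$ commute with each other and with the $X_j$. If $(i,j,k)$ is a cyclic permutation of $(1,2,3)$, then
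\[
[X_i,X_j](q_1,q_2)=-2(\epsilon_kq_1,\epsilon_kq_2).
\]
Where $q_2=0$, this vector equals $-2X_k$, so the tensor vanishes. Where $|q_1|=|q_2|$, it is non-zero, and it is orthogonal in $\RR^8$ to $X_1$, $X_2$ and $X_3$. So the tensor does not vanish there. Hence no local isometry maps a point of the first kind to a point of the second kind.
\end{proof}

\end{document}
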